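# Betting on the honest party: fair coin flipping under repeated aborts

Claude

*Autonomous unpublished manuscript*

**Abstract.** When $n$ parties flip a coin and all but one may cheat, each cheater can drop out at a moment of its choosing. The majority protocol of 1985 limits the resulting bias to $O(n/\sqrt r)$ in $r$ rounds, and improving on it with many parties has been an open problem. We give a polynomial-time protocol with bias $O(n^{13/18}\log^2 n\,\log r/\sqrt r)$, assuming signatures and constant-round secure computation with identifiable abort. A small constant bias therefore takes $\tilde O(n^{13/9})$ rounds instead of order $n^2$. The coin is the sign of a random walk whose steps are hidden by small private masks. Aborts that push the walk are correlated with the masks of the honest party, and the protocol uses this evidence to strengthen that party's masks without knowing who it is. Most steps are tiny, and a second set of masks prevents the adversary from saving its aborts for the large ones.

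## 1 Introduction

A shared coin must produce an outcome even when some of those flipping it walk away. Consider $n$ parties who generate random signs one after another and output the majority. A cheater who sees a sign first, and dislikes it, can refuse to continue. It is removed, but the sign is lost. The sum of $r$ signs has spread $\sqrt r$ and there can be $n-1$ cheaters, so the bias is of order $n/\sqrt r$. This is the protocol of Awerbuch et al. (1985).

A bias of order $1/r$ is unavoidable (Cleve, 1986). It is attained for two parties (Moran et al., 2009) and nearly attained for three (Haitner and Tsfadia, 2014), and Buchbinder et al. (2017) improve on majority for $n\le\frac12\log\log r$. Beyond that range, majority has remained the best published protocol against $n-1$ corruptions. Buchbinder et al. (2017, Section 1.5) list this gap among their open problems. For $n\ge r^{\Omega(1)}$ the factor $1/\sqrt r$ is necessary up to logarithms (Beimel et al., 2018), so the question there concerns the factor $n$. Must every abort be worth a whole step of the walk?

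Our approach rests on the one thing the adversary does not know, the randomness of an honest party $h$. Each party adds a private Gaussian mask of size $s<1$ to the next step. The adversary subtracts its own masks and sees the step plus the mask of $h$. If it aborts when the step looks negative, it also tends to abort when that mask is negative. The masks are opened afterwards, and a party whose masks are correlated with the aborts gets larger masks from then on. Up to logarithms, this limits the gain from discarding steps to $\sqrt n/s$. Cheaters can also withhold their own masks, which gains $ns$. For steps of a fixed size the two costs balance at $n^{3/4}$.

To go below this balance we hide the size of the steps as well. Only a fraction $\vartheta$ of them is large, and the same kind of evidence penalises an adversary whose aborts fall on large steps too often. Then about $\vartheta n$ aborts matter. They move the walk by $(\vartheta n)^{3/4}$, while its spread is $\sqrt{\vartheta r}$, so the bias improves by a factor $\vartheta^{1/4}$. Hiding the sizes has its own cost of $n^{2/3}$, which leads to $\vartheta=n^{-1/9}$ and to the exponent $13/18$.

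The paper makes three contributions.

1. *A protocol with bias $\tilde O(n^{13/18}/\sqrt r)$.* The bound holds against unbounded adversaries when the parties have a dealer whose calls can be aborted (Theorem 1). It holds against efficient adversaries with no dealer (Theorem 3).
2. *Protection without identification.* A deterministic rule for the mask sizes bounds the evidence accumulated by every surviving party, and keeps the total size of the masks linear in $n$ (Proposition 2).
3. *Control of timing as well as direction.* With high probability, all the aborts together displace the walk by $\tilde O(n^{2/3})$ (Theorem 2).

The bound improves on majority once $n\ge\log^4 r$ and $r$ is large. We do not determine the optimal exponent of $n$.

Section 2 describes the protocol. Section 3 develops the two tools of the analysis, Section 4 bounds the bias, and Section 5 removes the dealer. Section 6 covers earlier work and what remains open.

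## 2 Coin flipping under repeated aborts

### 2.1 Setting

There are $n\ge2$ parties, who communicate in synchronous rounds over a broadcast channel. At the outset an adversary corrupts at most $n-1$ of them. In each round it sees the honest messages before choosing its own. A protocol has *bias at most $\varepsilon$* if the honest parties always output a common bit, this bit is uniform when everyone is honest, and against every adversary it equals one with probability within $\varepsilon$ of $1/2$.

We first work in the *dealer model*, where the adversary is computationally unbounded. A party is *active* until it is removed. There are three operations, each taking one round.

- *Deal.* A dealer samples a public value, a sealed value, and private values for the active parties, from a law determined by the public history. The adversary sees the public value and the private values of the corrupt parties. It then either allows delivery or names a corrupt active party. In the second case that party is removed and nothing is delivered.
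- *Unseal.* The adversary sees the sealed value. It then either lets the value be published or names a nonempty set of corrupt active parties. In the second case they are removed and the value is lost.
- *Open.* Each active party publishes some designated private values. After seeing the honest ones, the adversary may withhold those of any corrupt parties, which are removed. It cannot alter a value.

Our output will be a function of the public history, so agreement is automatic. We may assume that exactly one party $h$ is honest, since an adversary can run further parties honestly. The protocol does not know $h$.

### 2.2 The masked random walk

The protocol has $R\ge n$ iterations. Logarithms are natural unless a base is shown. Put
$$
\vartheta=n^{-1/9},\qquad \sigma=n^{-1/3},\qquad L=\lceil\tfrac19\log_2 n\rceil,\qquad s_j=2^{-j}n^{-2/9}\quad(0\le j\le L),
$$
so that $s_L\le\sigma<s_{L-1}$. Put also
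$$
\beta=n^{2/3},\qquad \kappa=\sqrt{8\log R},\qquad \Lambda=3+\log n,\qquad B=6\Lambda\beta^2,\qquad B'=10\kappa\Lambda^{3/2}\beta^2 .
$$

A step of the walk is $a(x)z$. Here $z$ is standard normal, $a(x)=e^x/(1+e^x)$, and $x$ is independent of $z$ with density
$$
e^{-V(x)}\propto\frac{e^{\vartheta x}}{1+e^x},\qquad\text{so that}\qquad V'(x)=a(x)-\vartheta. \tag{1}
$$
The function $a$ is $\frac14$-Lipschitz. A change of variables shows that $a(x)$ has the law $\mathrm{Beta}(\vartheta,1-\vartheta)$. Hence
$$
\mathbb E\,a(x)=\vartheta,\qquad \mathbb E\,a(x)^2=\vartheta(1+\vartheta)/2. \tag{2}
$$

Each party $i$ has two public scores, $S_i$ for timing and $S_i'$ for direction. They determine its *weights*
$$
u_i=\sqrt{1+S_i^2},\qquad w_i=\sqrt{1+S_i'^2}.
$$
For a set $A$ of parties, $u(A)$ and $w(A)$ denote the sums of their weights.

**Algorithm 1 (masked random walk).** All scores start at zero. The following steps are run $R$ times.

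1. **Deal.** The dealer draws $x$, $z$ and, for each active $i$, standard normal variables $g_i,g_{i,0},\dots,g_{i,L}$, all independent. Party $i$ receives $g_i$ and the $g_{i,j}$. The public value $X$ and the sealed value $Y$ are
$$
X=x+\sigma\sum_i u_ig_i,\qquad Y=z+\sum_i w_i\sum_{j=0}^L s_jg_{i,j}.
$$
If the deal is aborted, the iteration is *void*: set $J=q=c=c'=0$ and start the next iteration. — The size and the direction of the step have separate masks.

2. **Unseal.** Unseal $Y$. If this is aborted, the iteration is *discarded at level* $d=0$; go to step 4. — The adversary gets its first look at the direction.

3. **Peel.** For $j=0,\dots,L-1$ in turn, open the $g_{i,j}$, and let $A^{(j)}$ be the set removed in that round. If
$$
s_j^2\,w(A^{(j)})\ge\sigma, \tag{3}
$$
the iteration is *discarded at level* $d=j+1$; go to step 4. If this never happens, the iteration is *kept*. — Small losses of masks are tolerated. After a discard, layer $d$ is still unopened.

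4. **Open the size.** Set
$$
q=\begin{cases}\sum_{j<L}s_j\,w(A^{(j)})&\text{if kept},\\ s_0&\text{if } d=0,\\ 0&\text{if } d\ge1,\end{cases}\qquad\qquad c=q/\sigma .
$$
Open the $g_i$, and let $\tilde x$ be $X$ minus the terms that were opened. — The stake $c$ is fixed before $g_h$ is seen.

5. **Open the rest.** Set $c'=a(\tilde x)/s_d$ if the iteration is discarded and $c'=0$ if it is kept. Open all remaining $g_{i,j}$. If the iteration is kept, let $\tilde z$ be $Y$ minus the terms opened in steps 3 and 5, and set $J=a(\tilde x)\tilde z$. Otherwise set $J=0$. — The stake $c'$ is fixed before $g_{h,d}$ is seen.

6. **Score.** For each party that is still active, set
$$
S_i\leftarrow S_i+\frac{c\,g_i}{\kappa\sqrt B},\qquad S_i'\leftarrow S_i'+\frac{c'g_{i,d}}{\kappa\sqrt{B'}},
$$
making the second update only after a discard. — The weights of a removed party never change again.

**Output** one if $\sum_{t\le R}J_t>0$ and zero otherwise, where a subscript $t$ refers to iteration $t$.

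If nobody aborts in iteration $t$, then $J_t=a(x_t)z_t$. In particular the output of an honest execution is uniform.

**Theorem 1 (Bias in the dealer model).** *For all $R\ge n\ge2$, Algorithm 1 takes at most $(L+4)R$ rounds and has bias at most*
$$
336\,(3+\log n)^{3/2}\,\frac{n^{13/18}\log R}{\sqrt R}.
$$

The proof is in Section 4.

## 3 Aborting leaves evidence

### 3.1 Masks give fair bets

Suppose the adversary sees a value $v$ only through $v+\tau g$, where $g$ belongs to the honest party. Whatever it can predict about the slope of the log density at $v$ is matched by what it can predict about $g/\tau$. The following statement is an exponential form of Stein's identity (Stein, 1981).

**Proposition 1 (One fair bet).** *Let $v$ have density $e^{-V}$ on $\mathbb R$, with $V$ twice differentiable and $V''\le1$. Let $g$ be standard normal and $\xi$ any random element, with $v,g,\xi$ independent. If $\tau>0$ and $\lambda$ is a function of $(v+\tau g,\xi)$, then*
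$$
\mathbb E\exp\Big\{\lambda\big(V'(v)-g/\tau\big)-\tfrac12\lambda^2(1+\tau^{-2})\Big\}\le1 .
$$

*Proof.* Condition on $\xi$ and on $y=v+\tau g$, which fixes $\lambda$. Then $v$ has density proportional to $e^{-U}$, where $U(v)=V(v)+(y-v)^2/(2\tau^2)$. We have $U'(v)=V'(v)-g/\tau$ and $U''\le K:=1+\tau^{-2}$. By Taylor's theorem,
$$
e^{-U(v)}\exp\{\lambda U'(v)-\lambda^2K/2\}\le e^{-U(v-\lambda)}.
$$
Integrate over $v$ and divide by $\int e^{-U}$. ∎

For $v=z$ the slope is $z$ itself, so the bet concerns the direction of a step. For $v=x$ it is $a(x)-\vartheta$ by (1), so the bet concerns how far the size exceeds its mean. This is the reason for the choice of density in (1).

### 3.2 From evidence to weights

By Proposition 1, an adversary can gain much only by making a sum $\sum_t c_tg_{t,h}/u_{t,h}$ large. The scoring rule prevents this for all surviving parties at once. The statement is deterministic, and $\|\cdot\|$ is the Euclidean norm.

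**Proposition 2 (The weights absorb the evidence).** *Let $\{1,\dots,n\}=P_1\supseteq\dots\supseteq P_{T+1}$ and $b>0$. Let $c_t\ge0$ satisfy $\sum_{t\le T}c_t^2\le b$, with $c_t=0$ whenever $P_{t+1}=P_t$. Starting from $S_1=0\in\mathbb R^n$, define*
$$
S_{t+1,i}=S_{t,i}+\frac{c_tg_{t,i}}{\kappa\sqrt b}\quad(i\in P_{t+1}),
$$
*leave the other coordinates unchanged, and put $u_{t,i}=(1+S_{t,i}^2)^{1/2}$. Suppose that for all $t\le T$,*
$$
\max_{i\in P_t}|g_{t,i}|\le\kappa,\qquad \Big|\sum_{i\in P_t}S_{t,i}g_{t,i}\Big|\le\kappa\|S_t\|. \tag{4}
$$

*(i) (Total weight.) $\sum_{i=1}^n u_{T+1,i}\le6n$.*

*(ii) (Evidence.) For every $h\in P_{T+1}$, $\ \big|\sum_{t\le T}c_tg_{t,h}/u_{t,h}\big|\le\kappa\Lambda\sqrt b$.*

*Proof.* (i) Put $\gamma_t=c_t/\sqrt b$ and $N=\max_{t\le T+1}\|S_t\|$. We have $\sum\gamma_t^2\le1$. At most $n$ of the $\gamma_t$ are nonzero, so $\sum\gamma_t\le\sqrt n$. By (4),
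$$
\|S_{t+1}\|^2-\|S_t\|^2\le2\gamma_t\Big(\|S_t\|+\sum_{i\in P_t\setminus P_{t+1}}|S_{t,i}|\Big)+n\gamma_t^2 .
$$
Each party leaves at most once and its score is then frozen. The inner sums therefore total at most $\sum_i|S_{T+1,i}|\le\sqrt nN$. Summing over $t$ and using $\gamma_t\le1$ gives $N^2\le4\sqrt nN+n$, so $N<5\sqrt n$. Hence $\sum_iu_{T+1,i}\le n+\sqrt nN\le6n$.

(ii) The function $\psi=\operatorname{arsinh}$ has $\psi'(S_{t,h})=1/u_{t,h}$ and $|\psi''|\le1$. Also $|S_{t+1,h}-S_{t,h}|\le\gamma_t$. Taylor's theorem gives
$$
\Big|\psi(S_{T+1,h})-\frac1{\kappa\sqrt b}\sum_{t\le T}\frac{c_tg_{t,h}}{u_{t,h}}\Big|\le\frac12\sum_t\gamma_t^2\le\frac12 .
$$
Finally, $|\psi(S_{T+1,h})|\le\log(1+10\sqrt n)\le\Lambda-\frac12$. ∎

Part (i) limits framing. The adversary knows its own masks and can raise the weights of corrupt parties, whose aborts then do more damage. It can raise their total by only a constant factor.

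## 4 Bias: the displacement of the walk

Let $M=\sum_{t\le R}a(x_t)z_t$ be the sum of all the steps drawn by the dealer, including the void and discarded ones. The pairs $(x_t,z_t)$ are i.i.d. whatever the adversary does. It is therefore enough to show that the realised walk ends close to $M$.

**Theorem 2 (Total displacement).** *Against every adversary, with probability at least $1-7/R$,*
$$
\Big|\sum_{t\le R}J_t-M\Big|\le\Delta:=21\,\kappa^2\Lambda^{3/2}\,n^{2/3}.
$$

The proof is in Appendix B. It accounts for four costs, shown here without logarithms. The parameters make each of them equal to $n^{2/3}$.

| source of displacement | size |
|---|---|
| masks of $z$ withheld on large steps | $\vartheta ns_0$ |
| large steps discarded at level $0$ | $\sqrt{\vartheta n}/s_0$ |
| discards under rule (3), and timing that escapes detection | $\sqrt{n/\sigma}$ |
| masks withheld in steps 4 and 5 | $n\sigma$ |

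The layers and rule (3) are needed for the third line. Without them, the adversary could remove $1/s_0$ parties at once and alter a step by a constant amount. The stakes of the timing bet would then be too large. Under rule (3) such a step is discarded, and the next layer supplies evidence about its direction.

*Proof of Theorem 1.* Each iteration takes at most $L+4$ rounds. Given all the $x_t$, the sum $M$ is centred normal with variance $Q=\sum_ta(x_t)^2$. So $P(M>0)=1/2$. By (2), $Q$ has mean at least $\vartheta R/2$, and its variance is at most $R\,\mathbb E\,a(x)^4\le\vartheta R$. Chebyshev's inequality gives $P(Q<\vartheta R/4)\le16/(\vartheta R)$. Bounding the normal density by its maximum,
$$
P(|M|\le\Delta)\le\frac{16}{\vartheta R}+\frac{4\Delta}{\sqrt{2\pi\vartheta R}} .
$$
The output equals $\mathbf 1\{M>0\}$ unless $|M|\le\Delta$ or the bound of Theorem 2 fails. Since $\vartheta R\ge1$ and $\Delta>700$, the bias is at most
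$$
\frac{23+1.6\Delta}{\sqrt{\vartheta R}}\le\frac{2\Delta}{\sqrt{\vartheta R}} .
$$
Now use $n^{2/3}/\sqrt\vartheta=n^{13/18}$ and $\kappa^2=8\log R$. ∎

## 5 A protocol without the dealer

Secure computation *with identifiable abort* (Aumann and Lindell, 2010) realises the following ideal process. The adversary receives the outputs of the corrupt parties. It then either lets the honest parties receive theirs or names a corrupt party to all of them.

We assume that unforgeable signatures exist, and that polynomially many parties can compute any efficient randomised functionality in this sense, in a constant number of rounds, against any number of static malicious corruptions. Buchbinder et al. (2017) also rely on constant-round secure computation, built from oblivious transfer. Ciampi et al. (2022) obtain identifiable abort in four rounds from standard assumptions.

**Theorem 3 (Bias against efficient adversaries).** *Under this assumption, let $n,r\ge2$ be polynomially bounded in the security parameter $k$. There is a polynomial-time $n$-party protocol with at most $r$ rounds whose bias, against polynomial-time adversaries corrupting up to $n-1$ parties, is*
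$$
O\Big(\frac{n^{13/18}\log^2n\,\log r}{\sqrt r}\Big).
$$
*All guarantees hold up to an error negligible in $k$.*

*Proof.* We implement the three operations, with values rounded to $k$ binary places as described in Appendix C.

A deal is one secure computation among the active parties. Besides sampling the values, it splits $Y$ into XOR shares, one for each party. It also generates a fresh signing key and signs every share and private value, together with its label and owner. Everyone receives $X$ and the verification key. To unseal or to open, the parties broadcast the relevant signed items. A party that does not supply valid ones is removed.

By sequential composition (Canetti, 2000), the secure computations can be replaced by ideal calls at negligible cost. Except with negligible probability no signature is forged, so a corrupt party can only publish its dealt value or be removed. A dealer-model adversary can simulate this execution. It generates the keys itself and gives the corrupt parties uniform shares. When it sees $Y$, it draws honest shares consistent with $Y$. Theorem 1 therefore applies.

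An iteration takes $O(\log n)$ rounds, so we can take $R$ of order $r/\log n$. If this gives $R<n$, the stated bound exceeds $1/2$ for a suitable constant, and the parity of one round of broadcast bits suffices. ∎

In particular, bias $\varepsilon$ is reached in $\tilde O(n^{13/9}/\varepsilon^2)$ rounds. Majority needs order $n^2/\varepsilon^2$.

## 6 Discussion

In Algorithm 1 a single abort can still remove a whole step. The improvement comes from making repeated aborts less effective, and the protocol never has to accuse or trust anyone to achieve it. A mistaken increase in a weight only enlarges a mask, and Proposition 2(i) bounds the total cost of such mistakes.

The closest protocols are those of Haitner and Tsfadia (2014) and Buchbinder et al. (2017). They also protect a random walk by adding noise, and give each subset of parties a backup value to use if the others abort. Their bounds degrade exponentially with $n$. Beimel et al. (2010) and Alon and Omri (2016) reach bias close to $1/r$ for a constant number of parties, when fewer than two thirds and three quarters of them, respectively, are corrupt. Hiding the rounds that matter goes back to Gordon et al. (2008) and Moran et al. (2009), and replacing a dealer by signed shares is standard in this literature. Ball et al. (2026) obtain fairness from delay functions, a timing assumption that we do not make.

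Correlating an adversary's decisions with individual noise is the principle of fingerprinting codes (Boneh and Shaw, 1998; Tardos, 2003) and of their interactive version (Steinke and Ullman, 2015). Those codes trace members of a coalition, whereas our evidence points to the party outside it. Beta priors appear in the fingerprinting lemma of Steinke and Ullman (2017), and Stein's identity in the score attack of Cai et al. (2023). Beimel et al. (2018) use the connection from the attacker's side: their adversary employs differential privacy so that its abort reveals little about who is honest.

The optimal exponent of $n$ remains open. The lower bound of Beimel et al. (2018), of order $1/(\sqrt r\log^m r)$ when $n^m\ge r$, does not match Theorem 3. The factor $\log r$ means that we do not improve on majority when $n$ is below a fixed power of $\log r$. Our protocol also uses general secure computation, whereas majority needs only one-way functions.

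## A Notation

| symbol | meaning |
|---|---|
| $P_t$, $A_t$ | parties active at the start of iteration $t$; parties removed during it |
| $u_{t,i}$, $w_{t,i}$ | weights at the start of iteration $t$ |
| $x_t,z_t$; $\tilde x_t,\tilde z_t$ | dealt values; their reconstructions, with $\tilde x_t=x_t$ if the iteration is void |
| $c_t=q_t/\sigma$, $c_t'$ | stakes of the timing and direction bets |
| $B$, $B'$ | budgets for $\sum c_t^2$ and $\sum c_t'^2$ |
| $\mathcal F_t$ | the adversary's coins and everything sampled in iterations $1,\dots,t$ |

The parameters satisfy
$$
n\sigma=\vartheta ns_0=s_0^{-3}=\beta,\qquad n/\sigma=\beta^2,\qquad s_0^2\le\sigma,\qquad L<\Lambda\le\kappa^2,\qquad \Lambda^{3/2}>7 .
$$

## B Proof of Theorem 2

We omit the index $t$ when discussing one iteration. Its weights are $\mathcal F_{t-1}$-measurable and at least one.

**(i) The timing bet.** Define
$$
e_t=q_t\big(a(x_t)-\vartheta\big)-c_tg_{t,h}/u_{t,h}.
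$$
Until $g_h$ is opened, the execution depends on $(x,g_h)$ only through $x+\sigma u_hg_h$. The value $q$ is determined before that moment. Fix $\lambda>0$ and apply Proposition 1 conditionally on $\mathcal F_{t-1}$. Take $v=x$, $g=g_h$, $\tau=\sigma u_h$ and multiplier $\lambda q$, and let $\xi$ consist of all the other variables of the deal. Since $q^2(1+\tau^{-2})\le2c^2$,
$$
\mathbb E\big[\exp(\lambda e_t-\lambda^2c_t^2)\mid\mathcal F_{t-1}\big]\le1. \tag{5}
$$

**(ii) The direction bet.** Define
$$
(e_t',\nu_t)=\begin{cases}\big(a(\tilde x_t)z_t-c_t'g_{t,h,d}/w_{t,h},\ \ 2c_t'^2\big)&\text{if discarded at level }d,\\ \big(a(x_t)z_t,\ \ 1\big)&\text{if void},\\ (0,\ 0)&\text{if kept}.\end{cases}
$$
We claim that, for every real $\lambda'$,
$$
\mathbb E\big[\exp(\lambda'e_t'-\lambda'^2\nu_t/2)\mid\mathcal F_{t-1}\big]\le1. \tag{6}
$$
Let $F_d$ equal the exponential in (6) if the iteration is discarded at level $d$, and one otherwise. Define $F_{\rm void}$ in the same way.

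Fix $d\in\{0,\dots,L\}$. Until $g_{h,d}$ is opened, the execution depends on $(z,g_{h,d})$ only through $z+s_dw_hg_{h,d}$. Whether the iteration is discarded at level $d$ is decided before that moment, and in that case so is $\tilde x$. Apply Proposition 1 with $v=z$, $g=g_{h,d}$, $\tau=s_dw_h$ and multiplier $\lambda'a(\tilde x)\mathbf 1\{\text{discarded at level }d\}$. On that event $a(\tilde x)^2(1+\tau^{-2})\le2c'^2$. Hence $F_d$ has conditional mean at most one.

The same holds for $F_{\rm void}$, because $z$ is standard normal given $x$ and the decision to abort the deal. At most one of these cases occurs, so the exponential in (6) equals
$$
1+(F_{\rm void}-1)+\sum_d(F_d-1).
$$
This proves (6).

**(iii) A good event.** Take $\lambda=\kappa/\sqrt{2B}$ in (5) and $\lambda'=\pm\kappa/\sqrt{3B'}$ in (6). The three running products are nonnegative supermartingales that start at one. By the maximal inequality of Ville (1939), each ever reaches $e^{\kappa^2/2}=R^4$ with probability at most $R^{-4}$. If none does, then for every $T\le R$,
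$$
\sum_{t\le T}c_t^2\le B\ \Longrightarrow\ \sum_{t\le T}e_t\le\kappa\sqrt{2B}, \tag{7}
$$
$$
\sum_{t\le T}\nu_t\le3B'\ \Longrightarrow\ \Big|\sum_{t\le T}e_t'\Big|\le\kappa\sqrt{3B'}. \tag{8}
$$

We also require, in every iteration, that $z$ and all the $g_i$ and $g_{i,j}$ are at most $\kappa$ in absolute value, and that
$$
\Big|\sum_{i\in P_t}S_{t,i}g_{t,i}\Big|\le\kappa\|S_t\|,\qquad \Big|\sum_{i\in P_t}S'_{t,i}g_{t,i,j}\Big|\le\kappa\|S'_t\|\quad(0\le j\le L).
$$
The scores are fixed before the deal. By the Gaussian tail bound, each requirement therefore fails with probability at most $2R^{-4}$. There are at most $(n+1)(L+2)+1\le3R^2$ requirements per iteration.

The total probability of failure is at most $6/R+3R^{-4}\le7/R$. The rest of the argument is deterministic and takes place on the complementary event. On it, condition (4) holds for both scores, whichever layers are used in step 6.

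**(iv) Bounds for one iteration.** Write $A=A_t$. First,
$$
q\le s_0w(A),\qquad q\le2,\qquad c^2\le Lw(A)/\sigma. \tag{9}
$$
These are trivial when $q=0$. If $d=0$, they follow from $q=s_0$, $w(A)\ge1$ and $s_0^2\le\sigma$. If the iteration is kept, the first is immediate, and (3) failed for every $j<L$. Thus $q\le\sum_{j<L}\sigma/s_j\le2\sigma/s_{L-1}\le2$. By Cauchy–Schwarz,
$$
q^2\le L\sum_{j<L}s_j^2\,w(A^{(j)})^2\le L\sigma w(A),
$$
which gives the third.

Next, the reconstruction errors are sums of withheld masks. A party in $A^{(j)}$ withholds layers $j,\dots,L$, whose scales sum to less than $2s_j$. In a kept iteration, a party removed after step 3 withholds only layer $L$ from $Y$, and $s_L\le\sigma$. Therefore
$$
|\tilde x-x|\le\kappa\sigma u(A),\qquad\text{and, if kept,}\qquad|\tilde z-z|\le2\kappa q+\kappa\sigma w(A). \tag{10}
$$

Finally,
$$
c'^2\le\frac{4w(A)}\sigma+\beta\Big(q\,a(x)+\frac{|\tilde x-x|}4\Big). \tag{11}
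$$
If $d\ge1$, rule (3) gives $c'^2\le4/s_{d-1}^2\le4w(A)/\sigma$. If $d=0$, then
$$
c'^2\le\frac{a(\tilde x)}{s_0^2}\le\frac{a(x)+|\tilde x-x|/4}{s_0^2},
$$
and we use $q=s_0$ and $s_0^{-2}\le s_0^{-3}=\beta$. In the other cases $c'=0$.

**(v) The budgets are never exceeded.** We show by induction on $T$ that
$$
\sum_{i=1}^nu_{T,i}\le6n,\qquad\sum_{i=1}^nw_{T,i}\le6n. \tag{12}
$$
For $T=1$ all weights equal one. Assume (12) for some $T\le R$. The sets $A_t$ are disjoint and the weights of removed parties are frozen. Hence, using (10) for the last bound,
$$
\sum_{t\le T}u_t(A_t)\le6n,\qquad\sum_{t\le T}w_t(A_t)\le6n,\qquad\sum_{t\le T}|\tilde x_t-x_t|\le6\kappa\beta. \tag{13}
$$

By (9) and (13), $\sum_{t\le T}c_t^2\le6Ln/\sigma\le B$. Both stakes vanish when nobody is removed. So Proposition 2 applies to the timing scores with $b=B$. Its part (i) gives the first half of (12) at $T+1$. Its part (ii), together with (7), (9) and (13), gives
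$$
\begin{aligned}
\sum_{t\le T}q_ta(x_t)&=\vartheta\sum_{t\le T}q_t+\sum_{t\le T}e_t+\sum_{t\le T}\frac{c_tg_{t,h}}{u_{t,h}}\\
&\le6\vartheta ns_0+\kappa(\sqrt2+\Lambda)\sqrt B\\
&\le6\beta+2\sqrt6\,\kappa\Lambda^{3/2}\beta\ \le\ 6\kappa\Lambda^{3/2}\beta .
\end{aligned}\tag{14}
$$
This inequality is what prevents the adversary from concentrating its aborts on the large steps.

Substituting (13) and (14) into (11),
$$
\sum_{t\le T}c_t'^2\le\big(24+6\kappa\Lambda^{3/2}+\tfrac32\kappa\big)\beta^2\le B'. \tag{15}
$$
Proposition 2 now applies to the direction scores with $b=B'$, and gives the second half of (12) at $T+1$. The induction is complete, and (13)–(15) hold for $T=R$.

**(vi) The displacement.** In each iteration,
$$
J-a(x)z=\big(a(\tilde x)-a(x)\big)z+\begin{cases}a(\tilde x)(\tilde z-z)&\text{if kept},\\ -a(\tilde x)z&\text{if discarded or void}.\end{cases}
$$
By (13), the first terms contribute at most $\frac32\kappa^2\beta$ in absolute value.

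For a kept iteration, (10) and $q\le2$ give
$$
a(\tilde x)|\tilde z-z|\le2\kappa q\,a(x)+\kappa|\tilde x-x|+\kappa\sigma w(A).
$$
By (13) and (14), these terms total at most $12\kappa^2\Lambda^{3/2}\beta+12\kappa^2\beta$.

At most $n$ iterations are void, so (15) gives $\sum_t\nu_t\le2B'+n\le3B'$. By (8) and Proposition 2(ii),
$$
\Big|\sum_{t\text{ not kept}}a(\tilde x_t)z_t\Big|\le\kappa(\sqrt3+\Lambda)\sqrt{B'}\le2\sqrt{10}\,\kappa^{3/2}\Lambda^{7/4}\beta\le7\kappa^2\Lambda^{3/2}\beta,
$$
where the last step uses $\Lambda\le\kappa^2$.

The three contributions sum to at most $(19\Lambda^{3/2}+13.5)\kappa^2\beta\le21\kappa^2\Lambda^{3/2}\beta$. ∎

## C Finite precision

Let the dealer draw the same real variables but hand out their roundings to $k$ binary places. Let all parameters and public quantities be computed to that accuracy.

The adversary's view is still a function of the corresponding unrounded values, and the stakes are fixed at the same moments. Proposition 1 therefore applies as before, with the computed weights and stakes. The deterministic estimates are applied to the computed scores themselves, so rounding errors add up without compounding. Each estimate changes by at most $2^{-k}\operatorname{poly}(n,R)$, which the slack in the constants of Proposition 2 and Appendix B absorbs.

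Every variable rounded by the dealer has a density bounded by one. Also, $x$ has exponential tails with rate at least $1/\operatorname{poly}(n)$. The rounded values can therefore be sampled in polynomial time, within negligible statistical distance, by inverting distribution functions at a higher polynomial precision.
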